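\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\ZZ{\mathbb Z}
\def\RR{\mathbb R}
\def\cp{{\mathbb C\mathbb P}_2}
\def\cpb{\overline{\mathbb C\mathbb P}_2}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newenvironment{proof}{\medskip\noindent{\bf Proof.}}{\hfill$\Box$\par\bigskip}
\newenvironment{xpl}{\par\medskip\noindent{\bf Example.}}{\hfill$\diamondsuit$\par\bigskip}

\begin{document}
\sloppy
\title{Scalar Curvature, Circle Sums, and the Word Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the existence of a metric of positive scalar curvature on a smooth closed $4$-manifold is algorithmically undecidable, even when the homeomorphism type is fixed in advance. Moreover, no system of mechanically checkable obstructions can account for all the smooth structures that fail to carry such a metric. The proof rests on a Seiberg-Witten estimate for sums of symplectic manifolds along circles, obtained from approximate finite coverings.
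\end{abstract}

\section{Introduction}

Which smooth closed manifolds admit Riemannian metrics of positive scalar curvature? In dimension $3$, the orientable ones are the connected sums of spherical space forms and copies of $S^1\times S^2$. For simply connected manifolds of dimension $\geq 5$, Gromov-Lawson \cite{gl} and Stolz \cite{stolz} reduced the question to the evaluation of one characteristic number. Dimension $4$ is different, since Seiberg-Witten theory \cite{witten} supplies obstructions that are invisible to both topology and index theory. Finding a complete set of obstructions in this dimension is a long-standing problem; see \cite{ros,lsurvey,blm} for background and partial results.

Some of the difficulty is of course topological. By Markov's theorem \cite{markov}, closed $4$-manifolds cannot be algorithmically classified, and recent work \cite{klr} shows that some quite small ones cannot even be recognized. The manifolds used in those arguments are told apart by their fundamental groups, however. One might therefore still hope for a criterion which, once the underlying topological manifold is known, picks out the smooth structures with positive scalar curvature. In any other dimension a closed topological manifold has only finitely many smoothings up to diffeomorphism \cite{ks}, so such a criterion amounts to a finite table. The purpose of this article is to show that in dimension $4$ there is no effective criterion at all.

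\begin{main}\label{A}
There is a smooth closed oriented $4$-manifold $M$ with the following property. No algorithm, given a smooth $4$-manifold homeomorphic to $M$, decides whether it admits a metric of positive scalar curvature.
\end{main}

Here a smooth $4$-manifold is presented to an algorithm as a PL triangulation, which in this dimension determines the diffeomorphism type.

The result has a quantitative form. Writing $s$ for the scalar curvature and $d\mu$ for the volume measure, recall that the {\em Yamabe invariant} of a smooth closed $4$-manifold $X$ is
$${\mathcal Y}(X)=\sup_{\gamma}\,\inf_{g\in\gamma}\ \frac{\int_X s_g\,d\mu_g}{\left(\int_X d\mu_g\right)^{1/2}},$$
where $\gamma$ runs over all conformal classes. It is positive exactly when $X$ carries a metric with $s>0$. We will use the sign of ${\mathcal Y}$ to encode the word problem of a group. The groups to which our method applies are the {\em sofic} ones, a class which contains all solvable groups and all residually finite groups; the definition is recalled in \S\ref{approx}.

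\begin{main}\label{B}
Let $\Gamma$ be a finitely presented sofic group. There is an algorithm which assigns to each word $u$ in the generators a smooth closed oriented $4$-manifold $M_u$ with fundamental group $\Gamma$, in such a way that
\begin{enumerate}
\item[\rm (i)] the $M_u$ are all homeomorphic;
\item[\rm (ii)] if $u=1$ in $\Gamma$, then ${\mathcal Y}(M_u)>0$; and
\item[\rm (iii)] if $u$ has infinite order in $\Gamma$, then ${\mathcal Y}(M_u)\leq -4\pi\sqrt{14}$.
\end{enumerate}
\end{main}

The manifold $M_u$ is the sum of two fixed symplectic manifolds along a circle in the class $u$. It is thus divided by a copy of $S^1\times S^2$ into two pieces with $b_+>0$, a situation normally associated with vanishing theorems for Seiberg-Witten invariants. The closest earlier estimates are of two kinds. Petean \cite{petean} and Sung \cite{sung} treated sums, along points or circles, in which one summand has $b_+=0$. Ishida and LeBrun \cite{il}, using the invariant of Bauer and Furuta \cite{bf,bauer}, treated connected sums with up to four summands having $b_+>0$; see also \cite{is}. In these results, one finds solutions of the Seiberg-Witten equations on the manifold itself, or on a finite cover. We will instead solve the equations on a sequence of other manifolds, which are only approximately covers of $M_u$.

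\begin{xpl}
Let $\Gamma=\ZZ$, and let $u$ be a generator. The $n$-fold cyclic cover of $M_u$ is again a sum of two symplectic manifolds along a single circle. One surgery on a $2$-sphere and one fiber sum along tori convert it into $X_n\#(S^1\times S^3)$, where $X_n$ is symplectic and $c_1^2(X_n)=7n$. Given a metric $g$ on $M_u$, these two operations can be performed on the pulled-back metric at a cost $C$ which does not depend on $n$. The Seiberg-Witten equations then yield
$$n\int_{M_u}s_g^2\,d\mu_g+C\geq 32\pi^2\cdot 7n,$$
and $C$ disappears when we divide by $n$ and let $n\to\infty$.

If $u$ is trivial, on the other hand, the cover has $n$ necks rather than one, and the cost of the repairs is no longer negligible. In this case $M_u$ turns out to be diffeomorphic to a connected sum of $S^1\times S^3$ with copies of $\cp$ and $\cpb$.
\end{xpl}

An obstruction to positive scalar curvature may involve an unbounded search, for instance through all finite covers, and so need not lead to a decision procedure even if it is complete. But our examples rule out complete obstructions of this kind, too.

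\begin{main}\label{C}
The manifold $M$ of Theorem \ref{A} can be chosen so that the following holds. Let $\mathcal O$ be any recursively enumerable collection of smooth closed $4$-manifolds, none of which admits positive scalar curvature. Then some smooth manifold homeomorphic to $M$ has negative Yamabe invariant, but is not diffeomorphic to any member of $\mathcal O$.
\end{main}

The fundamental group of our $M$ has unsolvable word problem. The method says nothing about the corresponding questions for simply connected manifolds.

\section{Monopole Classes}

Unless otherwise indicated, manifolds are smooth, closed, connected and oriented. We write $\chi$ and $\tau$ for the Euler characteristic and signature, so that a symplectic $4$-manifold has $c_1^2=2\chi+3\tau$.

Let $X$ be a $4$-manifold with $b_+\geq 2$. A class $a\in H^2(X,\RR)$ is a {\em monopole class} if it is the first Chern class of a spin$^c$ structure whose Seiberg-Witten equations are solvable for every metric. By the estimate of Witten \cite{witten}, in the sharp form due to LeBrun \cite{lpm}, every metric $g$ on $X$ then satisfies
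\begin{equation}\label{sw}
\int_X s_g^2\,d\mu_g\geq 32\pi^2(a^+)^2\geq 32\pi^2a^2,
\end{equation}
where $a^+$ is the self-dual part of the $g$-harmonic representative of $a$. The following known consequence is all the gauge theory we will need.

\begin{prop}\label{basic}
Let $X$ be a symplectic $4$-manifold with $(\chi+\tau)(X)\geq 6$, and let $\ell\geq 0$. Then every metric on $X\#\ell(S^1\times S^3)$ satisfies
$$\int s^2\,d\mu\geq 32\pi^2c_1^2(X).$$
\end{prop}
\begin{proof}
The hypothesis says that $b_+(X)\geq b_1(X)+2$. By Taubes \cite{taubes}, the canonical spin$^c$ structure has Seiberg-Witten invariant $\pm1$, and its Bauer-Furuta invariant is therefore non-zero \cite{bf}. Since $b_2(S^1\times S^3)=0$, Bauer's connected sum theorem \cite{bauer} implies that this invariant remains non-zero on $X\#\ell(S^1\times S^3)$; see \cite[Corollary 8]{il}. Hence $c_1(X)$ is a monopole class of the connected sum \cite[Proposition 6]{il}, and (\ref{sw}) applies.
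\end{proof}

Bounds of this type control the Yamabe invariant by way of the identity
\begin{equation}\label{yam}
\inf_g\int_Xs_g^2\,d\mu_g=\big[\min({\mathcal Y}(X),0)\big]^2,
\end{equation}
which holds for every closed $4$-manifold; see \cite{lky} or \cite[Proposition 12]{il}.

\section{Symplectic Building Blocks}\label{blocks}

By an {\em admissible torus} we mean an embedded symplectic torus of self-intersection zero. Gompf \cite{gompf} showed that the fiber sum of two symplectic $4$-manifolds along admissible tori is symplectic, once one form has been rescaled to make the areas of the tori agree. Admissible tori away from the gluing region remain admissible. Both $\chi$ and $\tau$ are additive under this operation, and hence so is $c_1^2$.

In the smooth category, the fiber sum of $X$ and $X'$ along square-zero tori is the upper boundary of the cobordism
\begin{equation}\label{trace}
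\big((X\sqcup X')\times[0,1]\big)\ \cup\ \big(T^2\times D^2\times[0,1]\big),
\end{equation}
where the two ends of the second piece are attached to tubular neighborhoods of the tori. The usual cell structure of $T^2$ divides this piece into handles of indices $1,2,2,3$.

Let $E=\cp\#9\cpb$ be the rational elliptic surface. A smooth fiber of $E$ is an admissible torus with simply connected complement. We write $X\#_TE$ for a fiber sum along $T\subset X$ and such a fiber. Van Kampen's theorem gives
\begin{equation}\label{kill}
\pi_1(X\#_TE)=\pi_1(X)/\langle\!\langle\pi_1(T)\rangle\!\rangle,
\end{equation}
whether or not $X$ is closed.

Most of our tori will be of the following type. Let $\Sigma$ be a surface with area form $\omega_\Sigma$, let $\theta,\varphi\in\RR/\ZZ$ be coordinates on $T^2$, and give $\Sigma\times T^2$ the symplectic form $\omega_\Sigma+d\theta\wedge d\varphi$. Any smooth loop $\gamma:\RR/\ZZ\to\Sigma$ determines a torus
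$$T(\gamma)=\{(\gamma(\theta),\theta,\varphi)\}.$$
The symplectic form restricts to $d\theta\wedge d\varphi$ on $T(\gamma)$, and the normal bundle is pulled back from the circle, so $T(\gamma)$ is admissible. Its fundamental group is generated by $\gamma\theta$ and $\varphi$, where we denote the coordinate circles by the names of their coordinates. A point $p\in\Sigma$, viewed as a constant loop, gives $T(p)=\{p\}\times T^2$. Since the graphs of generic loops are disjoint curves in the $3$-manifold $\Sigma\times S^1$, the corresponding tori are disjoint.

Our first building block is a variant of Gompf's construction of symplectic manifolds with prescribed fundamental group \cite{gompf}; cf.\ also \cite{bk}. Fix a presentation
$$\Gamma=\langle x_1,\ldots,x_a\mid r_1,\ldots,r_b\rangle,\qquad a\geq1,$$
and let $F$ be the free group on $x_1,\ldots,x_a$.

\begin{prop}\label{first}
There is a symplectic $4$-manifold $Y$ with
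$$\pi_1(Y)=F,\qquad c_1^2(Y)=8,\qquad(\chi+\tau)(Y)\geq 20,$$
containing disjoint admissible tori $T_0,T_1,\ldots,T_b$, such that $\pi_1(T_0)$ has trivial image in $F$, while for $j\geq1$ the image of $\pi_1(T_j)$ is conjugate to $\langle r_j\rangle$. Moreover,
$$N=Y\#_{T_1}E\#_{T_2}E\cdots\#_{T_b}E$$
has fundamental group $\Gamma$ and negative signature, and its fundamental class maps to zero in $H_4(\Gamma,\ZZ)$.
\end{prop}
\begin{proof}
We begin with a piece that supplies $c_1^2$. In the product of two surfaces of genus $2$, with standard curves $a_i,b_i$ and $c_i,d_i$ respectively, the Lagrangian tori
$$a_1\times c_1,\qquad b_1\times c_2,\qquad a_2\times d_1,\qquad b_2\times d_2$$
are disjoint and homologically independent. They therefore become symplectic after a small perturbation of the symplectic form \cite[Lemma 1.6]{gompf}. Let $B$ be the result of summing with $E$ along each of them. Then $B$ is simply connected by (\ref{kill}), and has $c_1^2=8$, $\chi+\tau=20$ and $\tau=-32$. A parallel copy of $a_1\times c_1$ gives an admissible torus $T_B\subset B$.

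Now let $\Sigma$ have genus $a$, with standard curves $\alpha_i,\beta_i$, and choose distinct points $p_0,p_1,p_2$ off these curves. Sum $\Sigma\times T^2$ with $E$ along $T(p_1)$ and along each $T(\beta_i)$. By (\ref{kill}), the complement of $T(p_2)$ in the resulting manifold has fundamental group
$$\pi_1(\Sigma-\{p_2\})/\langle\!\langle\beta_1,\ldots,\beta_a\rangle\!\rangle=F,$$
where $\alpha_i$ corresponds to $x_i$. The boundary of a tubular neighborhood of $T(p_2)$ has fundamental group generated by $\theta$, $\varphi$ and $\prod[\alpha_i,\beta_i]$, all of which are trivial in $F$. Let $Y$ be obtained by summing with $B$ along $T(p_2)$ and $T_B$. Since $B$ is simply connected, van Kampen's theorem gives $\pi_1(Y)=F$. Put $T_0=T(p_0)$ and $T_j=T(\gamma_j)$, where $\gamma_j$ is a generic loop representing $r_j(\alpha_1,\ldots,\alpha_a)$. The assertions about characteristic numbers follow by additivity, and $\pi_1(N)=\Gamma$ by (\ref{kill}).

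Finally, the cobordisms (\ref{trace}) join $N$ to the disjoint union of $\Sigma\times T^2$ with $B$ and several copies of $E$. The total cobordism has fundamental group $\Gamma$, so the classifying map of $N$ extends over it. The simply connected components contribute nothing to $H_4(\Gamma,\ZZ)$. Neither does $\Sigma\times T^2$, whose map to $B\Gamma$ factors up to homotopy through $\Sigma$.
\end{proof}

Our second building block is designed to fall apart under surgery on a loop. Put $H=S^2\times S^2$. We recall two facts from \cite[\S5.2]{gs}. If a $4$-manifold has a $\cpb$ summand, the two framings of any embedded loop are related by an isotopy, which sweeps an arc of the loop across the exceptional sphere. If the manifold is also simply connected, surgery on any loop has the effect of taking the connected sum with $H$.

\begin{prop}\label{second}
There are a simply connected non-spin $4$-manifold $Z$ of negative signature and symplectic $4$-manifolds $Q_m$, $m\geq1$, with the following properties.
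\begin{enumerate}
\item[\rm (a)] The group $\pi_1(Q_m)$ is infinite cyclic, generated by an embedded loop $\xi$. There is an admissible torus $T_Q\subset Q_m-\xi$ whose fundamental group maps trivially to $\pi_1(Q_m)$.
\item[\rm (b)] The manifold $Q_m$ has a $\cpb$ summand, and satisfies $c_1^2=-1$ and $\chi+\tau=b_2-|\tau|=4(m+1)$.
\item[\rm (c)] Surgery on $\xi$ produces $Z\#(m-1)E\#mH$.
\end{enumerate}
\end{prop}
\begin{proof}
Take $\Sigma=\RR^2/\ZZ^2$, with coordinates $(x,y)$. Let $\beta(\theta)=(0,\theta)$, and let
$$q_j=\Big(\frac14+\frac1{4(j+1)},\,0\Big),\qquad j\geq1.$$
Sum $\Sigma\times T^2$ with $E$ along each of $T(\beta),T(q_1),\ldots,T(q_m)$, using thin tubular neighborhoods, and make one small symplectic blow-up at a point with $x=\frac78$, $y=0$. This defines $Q_m$. By (\ref{kill}), its fundamental group is infinite cyclic, with generator
$$\xi=\{y=\tfrac12,\ \theta=\varphi=0\}.$$
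With $T_Q=T((\frac34,0))$, we obtain (a). Since $b_2=\chi=12(m+1)+1$ and $\tau=-8(m+1)-1$, we also have (b).

Let $Q_m'$ be the simply connected manifold obtained by surgery on $\xi$, using the coordinate framing. The tori
$$R=\{y=\tfrac12,\ \theta=0\},\qquad R^*=\{x=\tfrac12,\ \varphi=\tfrac12\}$$
miss all the tori along which we have summed. They meet transversely in one point, and $\xi$ lies on $R$ and misses $R^*$. The surgery compresses $R$ to an embedded sphere $\Lambda\subset Q_m'$. Translating $R$ slightly in the $y$-direction shows that $\Lambda$ has trivial normal bundle.

A meridian of $\Lambda$ bounds the punctured torus $R^*-R$, and so is the commutator of its $y$- and $\theta$-circles. Take the latter to be $\{x=\frac12,\ y=0,\ \varphi=\frac12\}$. By decreasing $x$, we can move it, without meeting $\Lambda$, to the boundary of the tubular neighborhood of $T(q_1)$. There it contracts in the attached copy of the complement of a fiber in $E$. The meridian is thus null-homotopic in $Q_m'-\Lambda$, and it follows that $Q_m'-\Lambda$ is simply connected.

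Surgery on $\Lambda$ therefore produces a simply connected manifold $Z_m$, which still has a $\cpb$ summand. Reversing this surgery, we find that
$$Q_m'\cong Z_m\#H.$$
Since both surgeries took place away from $T(q_{m+1})$, we also have $Z_{m+1}=Z_m\#_{T(q_{m+1})}E$.

We now use an argument going back to Mandelbaum \cite{mand}. In the cobordism (\ref{trace}) from $Z_m\sqcup E$ to $Z_{m+1}$, consider the level just below the $3$-handle. It is obtained from $Z_m\#E$ by surgery on two loops, and from $Z_{m+1}$ by surgery on one loop. Hence
$$Z_{m+1}\#H\cong Z_m\#E\#2H.$$
By induction, $Q_m'\cong Z_1\#(m-1)E\#mH$. As $\tau(Z_1)=-17$, we may take $Z=Z_1$.
\end{proof}

\section{Circle Sums}\label{sums}

Let $\gamma\subset X$ and $\xi\subset Q$ be oriented, framed, embedded loops in $4$-manifolds. The {\em circle sum} $X\#_\gamma Q$ is formed by deleting a tubular neighborhood $S^1\times B^3$ of each loop and identifying the boundaries by the product of the identity of $S^1$ with a reflection of $S^2$. We call the resulting hypersurface $S^1\times S^2$ the {\em neck}.

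When $Q=Q_m$, we will always use the loop $\xi$ of Proposition \ref{second}. The framings are then immaterial, because of the $\cpb$ summand. Since homotopic loops in a $4$-manifold are isotopic, $X\#_\gamma Q_m$ depends only on the free homotopy class of $\gamma$. Its fundamental group is $\pi_1(X)$, because $\pi_1(S^1\times S^2)\to\pi_1(Q_m-\xi)$ is an isomorphism.

\begin{lem}\label{neck}
Surgery on a sphere $\{{\rm pt}\}\times S^2$ in the neck of $X\#_\gamma Q$ yields the ordinary connected sum $X\#Q$, taken at points of $\gamma$ and $\xi$.
\end{lem}
\begin{proof}
The circle sum is the upper boundary of the cobordism obtained by attaching $S^1\times B^3\times[0,1]$ to $(X\sqcup Q)\times[0,1]$. This piece consists of a $1$-handle and a $2$-handle. The level between them is $X\#Q$, and the given sphere is the belt sphere of the $2$-handle.
\end{proof}

In the topological category, the choice of $\gamma$ makes no difference:

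\begin{prop}\label{homeo}
For any $X$ and $m$, the homeomorphism type of $X\#_\gamma Q_m$ is independent of $\gamma$.
\end{prop}
\begin{proof}
Hambleton and Teichner \cite{ht}, building on Freedman and Quinn \cite{fq}, proved that a closed oriented $4$-manifold with $\pi_1=\ZZ$ and $b_2-|\tau|\geq6$ is homeomorphic to the connected sum of $S^1\times S^3$ with a simply connected topological $4$-manifold. There is therefore a homeomorphism
$$h:Q^0\#(S^1\times S^3)\longrightarrow Q_m.$$
By Quinn's smoothing theorem for $0$- and $1$-handles \cite[\S8.1]{fq}, we may assume that $h$ is a diffeomorphism near a circle $S^1\times\{{\rm pt}\}$. The image of this circle generates $\pi_1(Q_m)$, and so is smoothly isotopic to $\xi$, up to orientation. The exterior of $\xi$ is consequently homeomorphic to $Q^0\#(S^1\times B^3)$. But every self-homeomorphism of $S^1\times S^2$ extends over $S^1\times B^3$, by \cite{gluck}. Hence $X\#_\gamma Q_m$ is homeomorphic to $X\#Q^0$.
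\end{proof}

We next identify the smooth structure that arises when $\gamma$ is trivial.

\begin{prop}\label{psc}
Let $N$ be as in Proposition \ref{first}, and let $\gamma\subset N$ be null-homotopic. For all sufficiently large $m$, the manifold $N\#_\gamma Q_m$ admits a metric of positive scalar curvature.
\end{prop}
\begin{proof}
The exterior of $\gamma$ is $N\#(D^2\times S^2)$, so Proposition \ref{second}(c) gives
\begin{equation}\label{dissolve}
N\#_\gamma Q_m\cong N\#Z\#(m-1)E\#mH.
\end{equation}
Let $D$ be obtained from $\#^a(S^1\times S^3)$ by surgery on loops representing $r_1,\ldots,r_b$. It has fundamental group $\Gamma$, and bounds a $5$-dimensional handlebody with the same fundamental group. Its signature and its class in $H_4(\Gamma,\ZZ)$ therefore vanish.

By Kreck's stable classification \cite{kreck}, two $4$-manifolds with fundamental group $\Gamma$ and non-spin universal covers become diffeomorphic after adding copies of $H$ to each, provided they have the same signature and the same class in $H_4(\Gamma,\ZZ)$. Setting $t=-\tau(N\#Z)>0$, we thus have
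$$N\#Z\#kH\cong D\#t\,\cpb\#k'H$$
for some $k,k'\geq0$, which do not depend on $m$. For $m\geq k$, the manifold (\ref{dissolve}) is then a connected sum of $D$ with copies of $\cp$, $\cpb$ and $H$. Positive scalar curvature is preserved by connected sums and, more generally, by surgeries of codimension $\geq3$ \cite{gl,sy}, so the claim follows.
\end{proof}

Fix such an $m$ once and for all, and write $Q=Q_m$. For $u\in F$, we now define
$$M_u=N\#_\gamma Q,$$
where $\gamma$ is a loop representing the image of $u$ in $\Gamma=\pi_1(N)$.

\section{Approximate Coverings}\label{approx}

The finite covers of $M_u$ correspond to actions of $F$ on finite sets in which every relator acts trivially. There may be too few of these for our purposes, so we will allow arbitrary actions of $F$, and keep track of the error. Given an action of $F$ on a finite set $\Omega$ and an element $w\in F$, let
\begin{eqnarray*}
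c_\Omega(w)&=&\mbox{the number of orbits of $\langle w\rangle$ in $\Omega$},\\
d_\Omega(w)&=&\mbox{the number of points of $\Omega$ moved by $w$}.
\end{eqnarray*}
Our main estimate is the following.

\begin{prop}\label{estimate}
Let $u\in F$, and let $g$ be any metric on $M_u$. There is a constant $C$ such that every action of $F$ on a set $\Omega$ of finite cardinality $n\geq1$ satisfies
$$\int_{M_u}s_g^2\,d\mu_g\ \geq\ 224\pi^2-\frac Cn\Big(c_\Omega(u)+\sum_{j=1}^bd_\Omega(r_j)\Big).$$
\end{prop}
\begin{proof}
Represent $u\in\pi_1(Y)$ by an embedded loop $\gamma$ missing $T_0,\ldots,T_b$, and set
$$P=Y\#_\gamma Q.$$
Then $\pi_1(P)=F$, and $M_u$ is obtained from $P$ by summing with $E$ along $T_1,\ldots,T_b$. Let $S=\{{\rm pt}\}\times S^2$ be a sphere in the neck of $P$. The surfaces $S,T_Q,T_0,T_1,\ldots,T_b$ are disjoint, and we fix disjoint tubular neighborhoods $\nu S,\nu T_Q,\nu T_0,\ldots,\nu T_b$ of them.

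\medskip\noindent
{\em The covering.} Let $P_\Omega\to P$ and $Y_\Omega\to Y$ be the $n$-sheeted coverings determined by $\Omega$; they need not be connected. Write $c=c_\Omega(u)$. The preimage of $\gamma$ in $Y_\Omega$ has one component for each orbit of $\langle u\rangle$. The manifold $P_\Omega$ is obtained from $Y_\Omega$ by $c$ circle sums, an orbit of length $k$ contributing a copy of the connected $k$-fold cyclic cover $Q^{(k)}$ of $Q$.

The fundamental groups of $S$, $T_Q$ and $T_0$ have trivial image in $F$, so each of these surfaces has $n$ lifts to $P_\Omega$. For $j\geq1$, the components of the preimage of $T_j$ correspond to the orbits of $\langle r_j\rangle$. Exactly $n-d_\Omega(r_j)$ of them project diffeomorphically to $T_j$, and the others together form a covering of degree $d_\Omega(r_j)$.

\medskip\noindent
{\em The modifications.} We alter $P_\Omega$ in three ways.
\begin{enumerate}
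\item For $j\geq1$, sum with $E$ along each component of the preimage of $T_j$ that projects diffeomorphically, using the same gluing map as in $M_u$. Leave the other components alone.
\item In each of the $c$ necks, do surgery on one lift of $S$.
\item In each of the $c$ summands $Q^{(k)}$, choose one lift of $T_Q$. Pair it with a lift of $T_0$ in the component of $Y_\Omega$ to which this summand is attached, and form the fiber sum along the pair. Use lifts of one fixed gluing map $\partial\nu T_Q\to\partial\nu T_0$ throughout.
\end{enumerate}
The lifts of $T_0$ in the third step can be chosen distinct, because a component of $Y_\Omega$ of degree $n'$ contains $n'$ lifts of $T_0$ and is attached to at most $n'$ summands. Call the resulting, possibly disconnected, manifold $X_\Omega$.

By Lemma \ref{neck}, the second step turns the circle sums into ordinary connected sums. These take place away from all the tori, so we may perform the fiber sums first. Doing so produces symplectic manifolds $X_1,\ldots,X_e$, one for each component of $Y_\Omega$. Each connected sum now joins some $X_i$ to itself. Hence
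$$X_\Omega\cong\coprod_{i=1}^e\big[X_i\#\ell_i(S^1\times S^3)\big],\qquad\sum_i\ell_i=c.$$
The quantity $\chi+\tau$ is at least $20$ for $Y$, and is positive for $Q$ and $E$, so it is at least $20$ for every $X_i$. Since the lengths of the orbits of $\langle u\rangle$ add up to $n$, and $c_1^2(E)=0$, we also have
$$\sum_ic_1^2(X_i)=n\,c_1^2(Y)+n\,c_1^2(Q)=7n.$$
Proposition \ref{basic} therefore shows that every metric on $X_\Omega$ satisfies
\begin{equation}\label{lower}
\int_{X_\Omega}s^2\,d\mu\geq224\pi^2n.
\end{equation}

\medskip\noindent
{\em The metric.} Let $W$ be the compact manifold obtained from $P$ by deleting the interiors of all the chosen tubular neighborhoods. Then $M_u$ is the union of $W$ with $\nu S$, $\nu T_Q$, $\nu T_0$ and copies $K_1,\ldots,K_b$ of the exterior of a fiber in $E$. All of these pieces inherit metrics from $g$.

We can also close up $W$ in a second way: attach $S^1\times B^3$ along $\partial\nu S$, join $\partial\nu T_Q$ to $\partial\nu T_0$ by a cylinder $T^3\times[0,1]$ according to our fixed gluing map, and put back $\nu T_1,\ldots,\nu T_b$. Extend $g|_W$ in any manner to a smooth metric $g'$ on this closed manifold, and let $C$ be the integral of $s_{g'}^2$ over the complement of $W$. None of these choices involves $\Omega$.

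By construction, $X_\Omega$ consists of an $n$-sheeted covering of $W$, together with
\begin{itemize}
\item $n-c$ copies of each of $\nu S$, $\nu T_Q$ and $\nu T_0$, and $n-d_\Omega(r_j)$ copies of each $K_j$; and
\item $c$ copies of each of $S^1\times B^3$ and $T^3\times[0,1]$, and, for each $j\geq1$, a covering of $\nu T_j$ of degree $d_\Omega(r_j)$.
\end{itemize}
Pull back $g$ to the covering of $W$ and to the pieces of the first kind, and pull back $g'$ to the pieces of the second kind. Near each gluing hypersurface the result is locally isometric either to $g$ or to $g'$, so we obtain a smooth metric on $X_\Omega$. It satisfies
$$\int_{X_\Omega}s^2\,d\mu\leq n\int_{M_u}s_g^2\,d\mu_g+C\Big(c+\sum_{j=1}^bd_\Omega(r_j)\Big).$$
Comparison with (\ref{lower}) completes the proof.
\end{proof}

To exploit this, we need actions in which the relators move few points, while $u$ has long orbits. These are provided by a notion due to Gromov \cite{gromov} and Weiss \cite{weiss}, which for finitely generated groups can be phrased as follows.

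\begin{defn}
A quotient $\Gamma$ of $F$ is {\bf sofic} if $F$ has actions on non-empty finite sets $\Omega_1,\Omega_2,\ldots$ such that, for every $w\in F$,
$$\lim_{i\to\infty}\frac{d_{\Omega_i}(w)}{|\Omega_i|}=
\begin{cases}0&\mbox{if $w=1$ in $\Gamma$,}\\ 1&\mbox{otherwise.}\end{cases}$$
\end{defn}

Amenable groups, and in particular solvable groups, are sofic, as are free products of sofic groups \cite{es}. We can now prove:

\setcounter{main}{1}
\begin{main}
Let $\Gamma$ be a finitely presented sofic group. The manifolds $M_u$ have fundamental group $\Gamma$, can be constructed algorithmically from $u$, and satisfy the following:
\begin{enumerate}
\item[\rm (i)] the $M_u$ are all homeomorphic;
\item[\rm (ii)] if $u=1$ in $\Gamma$, then ${\mathcal Y}(M_u)>0$; and
\item[\rm (iii)] if $u$ has infinite order in $\Gamma$, then ${\mathcal Y}(M_u)\leq-4\pi\sqrt{14}$.
\end{enumerate}
\end{main}
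\begin{proof}
Assertions (i) and (ii) are Propositions \ref{homeo} and \ref{psc}. For (iii), let $\Omega_i$ be as in the definition, and put $n_i=|\Omega_i|$. Then $d_{\Omega_i}(r_j)/n_i\to0$ for each $j$. For any $k\geq1$, the group $\langle u\rangle$ has at most $n_i/k$ orbits of length greater than $k$, and every other orbit is fixed pointwise by one of $u,u^2,\ldots,u^k$. Thus
$$\frac{c_{\Omega_i}(u)}{n_i}\leq\frac1k+\sum_{l=1}^k\Big(1-\frac{d_{\Omega_i}(u^l)}{n_i}\Big).$$
Since $u$ has infinite order in $\Gamma$, the sum tends to zero as $i\to\infty$. As $k$ was arbitrary, $c_{\Omega_i}(u)/n_i\to0$. Proposition \ref{estimate} now shows that every metric $g$ on $M_u$ has
$$\int_{M_u}s_g^2\,d\mu_g\geq224\pi^2,$$
and (iii) follows from (\ref{yam}).

It remains to describe the algorithm. Its fixed data are oriented triangulations of $N$ and of the exterior of $\xi$ in $Q$, together with edge loops in $N$ representing the generators. Given $u$, concatenate these loops, and use subdivision and general position to make the result embedded. Delete the interior of its second derived neighborhood. The boundary so created is PL homeomorphic to $S^1\times S^2$, so a search through subdivisions will find an orientation-reversing simplicial identification of it with the boundary of the exterior of $\xi$. We may require this identification to match the homology classes of the two oriented loops, since that condition can be checked. By \cite{gluck}, any two such identifications differ up to isotopy at most by a change of framing. Gluing therefore yields a triangulation of $M_u$.
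\end{proof}

\section{Decision Problems}

Theorem \ref{B} is silent about non-trivial elements of finite order, but a standard device from combinatorial group theory allows us to avoid them.

\begin{prop}\label{word}
Let $G$ be a finitely presented sofic group. There is an algorithm which assigns to the words $w$ in the generators of $G$ mutually homeomorphic smooth $4$-manifolds $M(w)$, such that ${\mathcal Y}(M(w))>0$ if $w=1$ in $G$, and ${\mathcal Y}(M(w))\leq-4\pi\sqrt{14}$ otherwise.
\end{prop}
\begin{proof}
The free product $\Gamma=G*\langle z\rangle$ of $G$ with an infinite cyclic group is finitely presented and sofic. Put $u=wzw^{-1}z^{-1}$. If $w=1$ in $G$, then $u=1$ in $\Gamma$. Otherwise $u$ is cyclically reduced of length $4$ in the free product, and so has infinite order. Now set $M(w)=M_u$, and apply Theorem \ref{B}.
\end{proof}

Kharlampovich \cite{kh} constructed a finitely presented solvable group $G$ with unsolvable word problem. Apply Proposition \ref{word} to this group, and let $M$ be the manifold assigned to the empty word. Since $M(w)$ is homeomorphic to $M$ for every $w$, and admits positive scalar curvature exactly when $w=1$ in $G$, we have proved:

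\setcounter{main}{0}
\begin{main}
No algorithm, given a smooth $4$-manifold homeomorphic to $M$, decides whether it admits a metric of positive scalar curvature.
\end{main}

Because $4\pi\sqrt{14}>40$, it is likewise impossible to compute the Yamabe invariants of the smoothings of $M$ to within an error of $20$. The same examples also give our last result.

\setcounter{main}{2}
\begin{main}
Let $\mathcal O$ be any recursively enumerable collection of smooth closed $4$-manifolds, none of which admits positive scalar curvature. Then some smooth manifold homeomorphic to $M$ has negative Yamabe invariant, but is not diffeomorphic to any member of $\mathcal O$.
\end{main}
\begin{proof}
Let $A$ be the set of words $w$ for which $M(w)$ is diffeomorphic to a member of $\mathcal O$. Two triangulations represent the same smooth $4$-manifold exactly when they are related by a finite sequence of bistellar moves \cite{pachner}, so $A$ is recursively enumerable. By Proposition \ref{word}, every word in $A$ is non-trivial in $G$. The trivial words are also recursively enumerable, since $G$ is finitely presented. If $A$ contained every non-trivial word, the word problem of $G$ would therefore be solvable. There is thus a non-trivial word $w\notin A$, and $M(w)$ is the required manifold.
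\end{proof}

\end{document}
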